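\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{nosep}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\tO}{\widetilde O}
\newcommand{\sH}{\mathsf H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\hk}{hk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title{Absence of Stark many-body localization at strong field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study spinless fermions on $\Z$ with nearest-neighbour interaction in a strong linear potential. At each fixed particle number, the spectrum is known to be pure point. We prove that the many-body system is nevertheless not localized. For almost all values of the hopping and the interaction that are small compared with the field, a signal of order one crosses a distance $L$ in time $L^{1+o(1)}$, along a sequence $L\to\infty$. Moreover, the local density cannot be dressed into a quasi-local conserved quantity.
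\end{abstract}

\section{Introduction}

An interacting quantum chain is called many-body localized if its local densities can be deformed into quasi-local conserved quantities, the \emph{l-bits} \cite{SPA,HNO}. The dynamical signature of this property is a logarithmic light cone: whatever the state, a signal needs a time exponential in $L$ to cross a distance $L$ \cite{KCA}.

It was proposed in \cite{Schulz,vN} that a strong linear potential can play the role of disorder, and signatures of such \emph{Stark many-body localization} have been seen in experiments \cite{Morong}. Its status in a perfectly linear potential has been debated ever since. A strong field makes the dipole moment approximately conserved, and in dipole-conserving models of finite range, long filled or empty domains block transport \cite{Sala,KHN}. Simulations of the Stark chain support this picture \cite{Doggen}. Other numerical studies find slow transport instead \cite{Zisling,Nandy}.

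There are few rigorous results. De Roeck, Hannani, Lerose and Vandenbosch \cite{DHLV} proved that the spectrum is pure point for any fixed number of particles. Kloss, Halimeh, Lazarides and Bar Lev \cite{Kloss} deduced delocalization from a reflection symmetry, assuming that the spectrum is non-degenerate. Their argument concerns the infinite-time limit in a finite chain and provides no time scale. The work closest to ours is by Shang, Kim and Kuwahara \cite{SKK}. They prove a projected logarithmic light cone for a fixed number of well-separated particles, and they exclude a logarithmic light cone in a pair-hopping model that conserves the dipole moment exactly. They leave open how information propagates in the standard Stark chain at positive density.

We address this question in the strong-field regime, where localization was most expected. We prove that the light cone is linear up to an arbitrarily small loss in the exponent, and that there are no l-bits. The parameters are fixed while distance and time tend to infinity, so this is not a statement about a prethermal time window. The signal is carried at half filling by a state made entirely of long filled and empty domains, that is, of the structures that are frozen at every fixed order of perturbation theory.

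\section{Result}

On the fermionic Fock space over $\ell^2(\Z)$, consider
\[
H=\sum_{x\in\Z}\Big(-g\,(c_x^*c_{x+1}+c_{x+1}^*c_x)-2h\,x\,n_x+U\,n_xn_{x+1}\Big),\qquad n_x=c_x^*c_x,
\]
with real $g,U$ and $h\neq0$. This is the direct sum over $N$ of the fermionic $N$-particle operators of \cite{DHLV}, with a nearest-neighbour pair potential. Let $\mathcal A$ be the norm closure of the algebra of local operators that conserve the particle number, and let $\tau_t(A)=e^{\ii tH}Ae^{-\ii tH}$. The dimensionless parameters are
\[
z=\frac{g}{2h},\qquad u=-\frac{U}{2h}.
\]

\begin{theorem}[Almost ballistic propagation]\label{thm:cone}
There is an absolute constant $z_0>0$ such that the following holds for Lebesgue almost every $(z,u)\in(-z_0,z_0)\times(-\frac12,\frac12)$. For every $\varepsilon>0$ there are arbitrarily large $L$ with
\[
\sup_{0\le t\le L^{1+\varepsilon}}\big\|[\tau_t(n_L),n_0]\big\|\ \ge\ \frac13 .
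\]
\end{theorem}

The commutator of two projections has norm at most $\frac12$, and by the Lieb--Robinson bound the above commutator is exponentially small for $t\le cL$. So the exponent $1$ is optimal.

\begin{corollary}
For these parameters there is no bound $\|[\tau_t(n_L),n_0]\|\le C(1+|t|)^{\beta}L^{-\alpha}$ with $\alpha>\beta\ge0$. In particular, there is no logarithmic light cone.
\end{corollary}

Our second result excludes l-bits, however slowly their tails decay. Let $\omega_{\rm empty}$ and $\omega_{\rm full}$ be the states on $\mathcal A$ in which all sites are empty, respectively occupied.

\begin{theorem}[Absence of l-bits]\label{thm:lbit}
For the same parameters, every $A\in\mathcal A$ with $\tau_t(A)=A$ for all $t$ satisfies
\[
\omega_{\rm empty}(A)=\omega_{\rm full}(A).
\]
In particular $\|A-n_0\|\ge\frac12$: no conserved element of $\mathcal A$ approximates $n_0$ better than the constant $\frac12$.
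\end{theorem}

\noindent\textbf{Remark 1.} Some parameters must be excluded. For $U=0$ the occupation numbers of the Stark orbitals are conserved, and both theorems fail. We do not know whether there are exceptional parameters with $gU\neq0$.
\medskip

\noindent\textbf{Remark 2.} There is no conflict with \cite{DHLV}, since the states that we use have about $L/2$ particles between $0$ and $L$.
\medskip

\noindent\textbf{Remark 3.} Like the definition of l-bits, our theorems refer to the operator norm. We do not prove that typical states thermalize. The lengths in the proof are also far beyond those of simulations and experiments.

\subsection{Plan of the proof}

We divide the chain into filled and empty domains of length about $\ell$, where $\ell\to\infty$ at fixed $z,u$. Because of the field, a domain wall has factorially decaying tails, and neighbouring walls are coupled by powers of
\[
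w=(|z|/\ell)^{\ell}.
\]
Any power of $w$ is much smaller than the level spacing $e^{-C\ell}$ of a bounded number of domains. In Sections \ref{sec:res}--\ref{sec:normal} we use this to eliminate, to any order in $w$, all degrees of freedom except the positions of the walls.

In Section \ref{sec:kink} we choose the lengths of the domains so that conservation of the dipole moment freezes the walls, except for one mobile kink which shifts the pattern by two sites. A similar shift occurs in the XXZ chain without field when a magnon crosses a domain \cite{GHE}. The kink obeys a periodic one-body Hamiltonian. In Section \ref{sec:flat} we show that its bandwidth is $w^{2+o(1)}$, by computing one Taylor coefficient and using subharmonicity in $z$ and $u$. The kink therefore travels a distance $w^{-\kappa}$ in time $w^{-\kappa-2-o(1)}$, with $\kappa$ as large as we wish.

\section{Notation and preliminaries}

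We divide $H$ by $-2h$. This rescales time and possibly reverses it, which is harmless because $H$ is real. After subtracting a multiple of the particle number, the Hamiltonian is
\[
D+zT-\frac u2\sum_x(n_x-n_{x+1})^2,\qquad D=\sum_x xn_x,\qquad T=\sum_x(c_x^*c_{x+1}+c^*_{x+1}c_x).
\]
We identify an occupation configuration $\sigma$ with its basis vector. Then $T$ is the adjacency matrix of the graph whose edges are single hops. On a finite interval, the \emph{height} of $\sigma$ is the function $x\mapsto\sum_{x'\le x}\sigma_{x'}$. For equal particle numbers, the graph distance $\dist(\sigma,\sigma')$ is the $\ell^1$ distance of the heights. We write $\delta(\sigma,\sigma')$ for the number of points where the heights differ. A bond is \emph{broken} if its two sites have different occupations.

A \emph{pattern} consists of a finite interval $\Lambda$ and half-integers $y_0<\dots<y_{2m}$, the \emph{walls}, which divide $\Lambda$ into pieces of length $\ell+O(1)$. The reference configuration is empty to the left of $y_0$ and changes its value at each wall. We put $\varsigma_j=(-1)^{j+1}$, so that $\varsigma_j=1$ if the filled side of $y_j$ is on the left. A \emph{defect} is a site where $\sigma$ differs from the reference configuration, and $d(x)$ is the distance from $x$ to the nearest wall. The \emph{block} $B_j$ consists of the sites nearest to $y_j$, with ties going to the left. Its \emph{charge} is its particle number minus that of the reference configuration.

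For an interval $X\subset\Lambda$ that does not end at a wall, let
\[
H_X=D_X+zT_X-u\,\nu_X .
\]
Here $D_X,T_X$ contain the terms inside $X$. The number $2\nu_X$ counts the broken bonds meeting $X$, minus the number of walls in $X$, with the configuration continued by the reference one outside $X$. For two such intervals that meet at the bond $(x,x+1)$,
\begin{equation}\label{eq:cut}
H_{X\cup X'}=H_X+H_{X'}+K_x .
\end{equation}
The coupling $K_x$ is $z$ times the hopping on this bond, plus $u$ times the indicator that both its sites are defects. It annihilates configurations with no defect at $x$ or $x+1$.

Let $\tau^\Lambda_t$ be the dynamics of $H_\Lambda$. If $A\in\mathcal A$ is local and at distance $r$ from $\Lambda^c$, then the Lieb--Robinson bound, whose constants do not depend on on-site terms \cite{NSY}, gives
\begin{equation}\label{eq:LR}
\|\tau_t(A)-\tau_t^\Lambda(A)\|\le C_A\,e^{C|t|-r}.
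\end{equation}

For integers $\xi=(\xi_j)$, let $\sigma_\xi$ be the configuration with sharp walls at $y_j+\xi_j$. Its charge in $B_j$ is $\varsigma_j\xi_j$, and its dipole moment is
\begin{equation}\label{eq:dipole}
D(\xi)=D(0)+\sum_j\varsigma_jy_j\xi_j+Q(\xi),\qquad Q(\xi)=\frac12\sum_j\varsigma_j\xi_j^2 .
\end{equation}

\subsection{Conventions}
\begin{enumerate}
\item The integer $\ell$ is large. \emph{Bounded} means bounded independently of $\ell,z,u$ and $m$. All displacements $\xi_j$, and the block charges of all vectors that we construct, are bounded.
\item We allow complex parameters with $0<|z|\le z_1$ and $|u|\le\frac12$, where $z_1<\frac1{40}$ is a small absolute constant.
\item We put $e^{\theta}=(\ell/|z|)^{1/4}$, so that $e^{-\theta\ell}=w^{1/4}$.
\item $A\lesssim B$ means $A\le w^{-o(1)}B$, where $o(1)\to0$ as $\ell\to\infty$, uniformly in $z,u,m$. We write $\tO(B)$ for an object of norm $\lesssim B$. Note that $C^\ell\lesssim1$ and $e^{\theta\,o(\ell)}\lesssim1$. In particular, the Hilbert space of boundedly many blocks has dimension $\lesssim1$.
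\item $\langle v,v'\rangle=\sum_\sigma v(\sigma)v'(\sigma)$ is bilinear, and \emph{symmetric} refers to transposition. The Hermitian product is $(v,v')$, and $\|\cdot\|$ is its norm.
\end{enumerate}

\subsection{Basic properties of a single wall}

The configurations reached by hopping from one sharp wall of type $\varsigma$ are labelled by Young diagrams $\lambda$, and a hop adds or removes a box. The diagram $\lambda$ changes $D$ by $\varsigma|\lambda|$. It changes the height at $\hk(\lambda)$ consecutive points, where $\hk(\lambda)$ is its largest hook length. Let $\nu(\lambda)\le\min(|\lambda|,\sqrt{2|\lambda|})$ be the number of removable boxes. Then $\lambda$ has $2\nu(\lambda)+1$ neighbours, and equally many broken bonds.

An \emph{ideal} is a finite set $I$ of diagrams that contains the one-box diagram $\square$ and is closed under removing boxes. On $\ell^2(I)$ we consider
\[
W^I=\varsigma|\lambda|+zT-u\,\nu(\lambda).
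\]
If $X$ contains one wall, then $H_X$ at fixed particle number equals $W^I$ plus an integer, with $I$ the set of diagrams in a rectangle. We also use $I_0=\{|\lambda|\le\ell/20\}$ and $I_1=\{|\lambda|\le4\ell\}$.

\begin{lemma}\label{lem:wall}
For $|z|\le\frac1{40}$ and $|u|\le\frac34$, the operator $W^I$ has an eigenvalue $e^I$ and an eigenvector $\varphi^I$ with $\langle\varphi^I,\varphi^I\rangle=1$. They are holomorphic in $(z,u)$, real for real parameters, and satisfy:
\begin{enumerate}
\item $|e^I|\le16|z|^2$, $\ \|\varphi^I-\ket\emptyset\|\le C|z|$ with an absolute $C$, and $|\varphi^I(\lambda)|\le2(16|z|)^{|\lambda|}/\sqrt{|\lambda|!}$.
\item $|\varphi^I(\lambda)|\lesssim w^{\hk(\lambda)/\ell}$ and $\sum_\lambda e^{\theta|\lambda|}|\varphi^I(\lambda)|\lesssim1$.
\item If $I\supset I_0$, then $|e^I-e^{I_0}|+\sum_\lambda e^{\theta|\lambda|}|\varphi^I(\lambda)-\varphi^{I_0}(\lambda)|\lesssim w^{1/80}$.
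\end{enumerate}
\end{lemma}

\begin{proof}
First normalize by $\varphi(\emptyset)=1$. The eigenvalue is then $z\varphi(\square)$, and the remaining equations are
\begin{equation}\label{eq:fix}
\varphi(\lambda)=z\,\frac{\varphi(\square)\varphi(\lambda)-(T\varphi)(\lambda)}{\varsigma|\lambda|-u\nu(\lambda)},\qquad\lambda\ne\emptyset .
\end{equation}
The denominator has modulus at least $|\lambda|/4$. Put $\zeta=16|z|$ and $f(\lambda)=\zeta^{|\lambda|}\dim\lambda/|\lambda|!$, where $\dim\lambda$ is the number of standard tableaux. The sum of $\dim$ over the lower neighbours of $\lambda$ is $\dim\lambda$, and over the upper neighbours it is $(|\lambda|+1)\dim\lambda$. Hence $Tf\le(|\lambda|/\zeta+\zeta)f$.

If $|\varphi|\le f$, the right side of \eqref{eq:fix} is therefore at most $(\frac14+128|z|^2)f\le f$ in modulus. On this set it is a contraction in the supremum norm, with constant $20|z|\le\frac12$, because $\lambda$ has at most $3|\lambda|$ neighbours. This gives a holomorphic solution with $|\varphi|\le f$. Since $\sum_{|\lambda|=n}(\dim\lambda)^2=n!$, we have $\sum f^2\le e^{\zeta^2}$, so we can normalize, and Item 1 follows.

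By the hook length formula, keeping only the first row and column, $f(\lambda)\le(32|z|)^{k}/k!$ with $k=\hk(\lambda)$. This is at most $e^{32\ell}w^{k/\ell}$. The second bound in Item 2 follows from Item 1, as there are at most $2^n$ diagrams with $n$ boxes.

For Item 3, let $n_0=\lfloor\ell/20\rfloor$. The restriction to $I_0$ of the solution for $I$ solves the equation for $I_0$ up to an error at most $\zeta^{n_0}/\sqrt{n_0!}$. By the contraction property, the two solutions differ on $I_0$ by at most twice this number. Outside $I_0$ we use Item 1. Both contributions are at most $C^\ell(|z|^{3/4}\ell^{-1/4})^{n_0}\lesssim w^{1/80}$.
\end{proof}

On a union of consecutive blocks, the \emph{dressed state} $\phi_\xi$ is the tensor product of the vectors $\varphi^{I_0}$ built on the walls at $y_j+\xi_j$. All its defects have $d(x)<\ell/10$. Different $\xi$ have different charges, so $\langle\phi_\xi,\phi_{\xi'}\rangle=\delta_{\xi\xi'}$. We set
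\[
E(\xi)=D(\xi)+\sum_je_j,
\]
where $e_j$ is the eigenvalue $e^{I_1}$ for the type $\varsigma_j$.

\section{Resonances are rare}\label{sec:res}

Cut an interval into cells that contain at most one wall each, drop the couplings $K_x$, and fix the particle number in each cell. A cell without a wall is called \emph{plain}. A \emph{cut operator} is an operator of the form
\[
\mathsf L=\sum_{\text{wall cells}}(W^I-e^I)+\sum_{\text{plain cells }c}H_c+\text{an integer}.
\]
If the plain cells have no defects, then $\varphi=\bigotimes\varphi^I$ is an eigenvector with an integer eigenvalue. If this integer is zero, we set $\pi=\ket\varphi\bra\varphi$. In all other cases we set $\pi=0$. The reduced resolvent is
\[
\mathsf G=(\mathsf L+\pi)^{-1}-\pi,\qquad \mathsf L\mathsf G=1-\pi .
\]
Let $\Gamma_\ell(z,u)\in[1,\infty]$ be the supremum of $\max(1,\|\mathsf G\|)$ over all cut operators with at most $\log\log\ell$ cells, each of length at most $2\ell$. We call $(z,u)$ \emph{nonresonant} at scale $\ell$ if
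\[
\Gamma_\ell(z,u)\le e^{\ell\sqrt{\log\ell}} .
\]
In that case $\Gamma_\ell\lesssim1$.

\begin{lemma}\label{lem:res}
\begin{enumerate}
\item If $\im u>0$ and $|\im z|\le\frac1{10}\im u$, then $\Gamma_\ell\le\ell/\im u$.
\item For real $z$ and $s\ge1$, the set of $u\in[-\frac12,\frac12]$ with $\Gamma_\ell>s$ has measure at most $e^{C\ell\log\log\ell}/s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point is that every excitation breaks additional bonds. The space of a wall cell is the direct sum of the invariant subspaces $\C\varphi^I$ and $\{\psi:\langle\varphi^I,\psi\rangle=0\}$, with projections of norm at most $2$. A unit vector $\psi$ in the second subspace has $|\psi(\emptyset)|\le C|z|$. Hence
\begin{equation}\label{eq:trans}
(\psi,\nu\psi)\ge\tfrac9{10}
\end{equation}
if $z_1$ is small. The same holds for every unit vector of a plain cell with a defect.

1) We have $|(\psi,T\psi)|\le(\psi,(2\nu+1)\psi)$. Cauchy's estimates and the reality of $e^I$ for real parameters give $|\im e^I|\le\frac1{10}\im u$. So the vectors in \eqref{eq:trans} satisfy $\im(\psi,(W^I-e^I)\psi)\le-\frac12\im u$, and likewise for $H_c$. Decompose the whole space into tensor products of the invariant subspaces. On each of them, except possibly $\C\varphi$, the numerical range of $\mathsf L$ lies below $-\frac12\im u$. On $\C\varphi$, the operator $\mathsf L$ is an integer. Thus $\|\mathsf G\|\le C^{\log\log\ell}/\im u$.

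2) The eigenvalues of each cell can be labelled analytically in $u$, with derivatives $-(\psi,\nu\psi)$. Moreover $\partial_ue^I=O(z^2)$. By \eqref{eq:trans}, each eigenvalue branch of $\mathsf L$, except that of $\varphi$, has its derivative in $[-\ell^2,-\frac12]$. It is therefore within $1/s$ of $\Z$ on a set of measure at most $C\ell^2/s$. Up to integer shifts there are at most $e^{C\ell\log\log\ell}$ branches.
\end{proof}

\section{An approximate resolvent}\label{sec:par}

The couplings $K_x$ are not small, and a highly excited wall can send a particle to any prescribed cut. We will let the cuts depend on the configuration, in such a way that reaching a cut lowers a suitable weight. The weight is an extremum over decompositions, in the spirit of Graf's construction in $N$-body scattering \cite{Graf}.

Let $\beta_k=\frac\ell8\big(1+\frac1{k+1}\big)$ for $k\ge0$. For a configuration with defect set $\mathcal D$, define
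\begin{equation}\label{eq:Phi}
\Phi(\sigma)=\min_{A\subset\mathcal D}\Big(\beta_1+\dots+\beta_{|A|}+\sum_{x\in\mathcal D\setminus A}d(x)\Big).
\end{equation}
As a function of $\mathcal D$, it is monotone and subadditive. A hop either moves a defect by one site, or creates or removes two defects with $d=\frac12$. So it changes $\Phi$ by at most $1$. We set
\[
\|v\|_*=\sum_\sigma e^{\theta\Phi(\sigma)}|v(\sigma)|,
\]
and use the same symbol for the induced norm of operators on the whole chain. We record three facts for a union $X$ of boundedly many blocks.
\begin{itemize}
\item For vectors $v,v'$ on $X$, the operator $\ket v\bra{v'}\otimes1$ has $*$-norm at most $\|v\|_*\|v'\|_*$. This follows from subadditivity and monotonicity.
\item A symmetric or antisymmetric operator $A$ on $X$ has entries bounded by $\|A\|_*$. Hence $\|A\|\lesssim\|A\|_*$.
\item By Lemma \ref{lem:wall}, and since the couplings between blocks annihilate $\phi_\xi$,
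\begin{equation}\label{eq:quasi}
\|\phi_\xi\|_*\lesssim1,\qquad\|(H_X-E(\xi))\phi_\xi\|_*\lesssim w^{1/80}.
\end{equation}
\end{itemize}

From now on we fix an integer $M\ge12$, which sets the accuracy, and put $\gamma=\frac1{64}(8M+2)^{-2}$. Let $\chi$ be the indicator of $\{\Phi>M\ell\}$. Then
\begin{equation}\label{eq:chi}
\|\chi v\|\le w^{M/4}\|v\|_* .
\end{equation}

\begin{lemma}\label{lem:par}
Let $(z,u)$ be nonresonant, possibly complex. Let $X$ be a union of boundedly many consecutive blocks, $D_0\in\Z$, and $E=D_0+\sum_je_j$. Let $\Pi=\sum_{D(\xi)=D_0}\ket{\phi_\xi}\bra{\phi_\xi}$. On vectors with bounded charges there are linear maps $G,Y$ such that
\begin{equation}\label{eq:par}
(H_X-E)G=(1-\Pi)(1-\chi)-Y
\end{equation}
and
\[
\|Gv\|+\|Yv\|\lesssim\|v\|,\qquad\|Gv\|_*\lesssim\|v\|_*,\qquad\|Yv\|_*\lesssim w^\gamma\|v\|_* .
\]
They conserve the particle number and change each block charge by at most $8M$. If all defects of $v$ in an extreme block of $X$ have $d<\ell/10$, then $Gv$ has no defect at that endpoint of $X$.
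\end{lemma}

\begin{proof}
If $\Phi(\sigma)>M\ell$, put $G\sigma=Y\sigma=0$. Otherwise let $A$ be a minimizer in \eqref{eq:Phi} of smallest size $k$. Then $k\le8M$. By minimality, the defects in $A$ have $d\ge\beta_k$ and the others have $d\le\beta_{k+1}$. Cut $X$ at distance $\lfloor(\beta_k+\beta_{k+1})/2\rfloor$ on both sides of each wall. The defects in the plain cells are then exactly those of $A$.

In the sector of $\sigma$, let $\mathsf L$ be the sum of the cell Hamiltonians minus $D_0+\sum e^I$. Define $G\sigma=\mathsf G\sigma$. By \eqref{eq:cut}, the identity \eqref{eq:par} holds with
\begin{equation}\label{eq:Y}
Y\sigma=(\pi-\Pi)\sigma-\Big(\sum e^I-\sum e_j\Big)G\sigma-\sum_{\text{cuts}}K_xG\sigma .
\end{equation}
The unweighted bounds follow from nonresonance. The statements on charges and endpoints hold because $\mathsf G$ conserves the particle number of each cell.

\emph{Step 1: the cut resolvent.} Let $\cN=\sum_j|\lambda_j|$ be the number of boxes in the wall cells. On our sector, $\cN$ differs by a constant from the sum of $d(x)$ over the defects in these cells, and $\cN(\sigma)\le M\ell$. We claim that
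\begin{equation}\label{eq:agmon}
\|e^{\theta\cN}\mathsf G\sigma\|\lesssim e^{\theta\cN(\sigma)} .
\end{equation}
The operator $\widehat H=\sum_j\varsigma_jW^{I_j}$, with one term per wall cell, commutes with $\mathsf G$. We compare its exponential with that of $\cN$; a similar comparison of energy and dipole moment is used in \cite{SKK}. Write $\widehat H=\cN+B$ and put $\alpha=\ell^{-1/4}$. For $0\le s\le(1+2\alpha)\theta$ we have $|z|e^s\le C\ell^{1/4}$. Since $\nu(\lambda)\le\sqrt{2|\lambda|}$, unit vectors satisfy
\[
(1+\alpha)\,|(\psi,e^{s\cN}Be^{-s\cN}\psi)|\le C\ell^{1/4}(\psi,\sqrt{\cN+1}\,\psi)\le\alpha(\psi,\cN\psi)+C\ell^{3/4}.
\]
The operators $A_1(s)=e^{s\cN}e^{-(1+\alpha)s\widehat H}$ and $A_2(s)=e^{(1+\alpha)s\widehat H}e^{-(1+2\alpha)s\cN}$ solve
\begin{align*}
A_1'&=\big(-\alpha\cN-(1+\alpha)e^{s\cN}Be^{-s\cN}\big)A_1,\\
A_2'&=A_2\big(-\alpha\cN+(1+\alpha)e^{(1+2\alpha)s\cN}Be^{-(1+2\alpha)s\cN}\big).
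\end{align*}
Both generators have real part at most $C\ell^{3/4}$ for $s\le\theta$. Hence $\|A_i(\theta)\|\le e^{C\theta\ell^{3/4}}\lesssim1$. Now \eqref{eq:agmon} follows from $e^{\theta\cN}\mathsf G=A_1(\theta)\,\mathsf G\,A_2(\theta)\,e^{(1+2\alpha)\theta\cN}$.

\emph{Step 2: the gain at the cuts.} For $\sigma'$ in the sector of $\sigma$, use in \eqref{eq:Phi} the set $A'$ of its $k$ defects in plain cells. This gives
\begin{equation}\label{eq:comp}
\Phi(\sigma')\le\Phi(\sigma)+\cN(\sigma')-\cN(\sigma).
\end{equation}
Together with \eqref{eq:agmon}, it yields $\|G\sigma\|_*\lesssim\|\sigma\|_*$.

Suppose that $\sigma'$ has a defect next to a cut. If this defect lies in a wall cell, add it to $A'$. If it lies in a plain cell, remove it from $A'$. In both cases the bound \eqref{eq:comp} improves by at least
\[
\frac{\beta_k-\beta_{k+1}}2-2=\frac{\ell}{16(k+1)(k+2)}-2 .
\]
Only such $\sigma'$ contribute to $K_xG\sigma$, so $\|K_xG\sigma\|_*\lesssim w^\gamma\|\sigma\|_*$.

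The other two terms in \eqref{eq:Y} have $*$-norm $\lesssim w^{1/80}\|\sigma\|_*$ by Item 3 of Lemma \ref{lem:wall}. Here we use that $\pi\sigma=\Pi\sigma=0$ if $k\ge1$, while for $k=0$ the charges of the wall cells are those of the blocks.
\end{proof}

\section{Dressed walls are stable to all orders}\label{sec:normal}

We now perform a local Schrieffer--Wolff transformation, cf.\ \cite{BDL}, using Lemma \ref{lem:par} in place of energy denominators.

A \emph{local sum} of range $R$ is a sum $\sum_XA_X$ of real operators on unions $X$ of at most $R$ consecutive blocks, with boundedly many terms for each $X$. We require that $A_X$ conserves the particle number and changes each block charge by at most $R$. We also require that it is determined by the pattern within $R$ blocks of $X$, covariantly under translations.

\begin{theorem}\label{thm:normal}
There is $R$, depending only on $M$, such that the following holds for real nonresonant $(z,u)$. There is an orthogonal operator $\cU$, which is a product of boundedly many $e^S$ with $S$ an antisymmetric local sum and $\|S_X\|\lesssim w^\gamma$, and there is a symmetric local sum $\sum_X\mathsf k_X$ of range $R$ with $\|\mathsf k_X\|\lesssim w^\gamma$, such that whenever all $|\xi_j|\le2$:
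\begin{enumerate}
\item $\mathsf k_X\phi_\xi$ is a linear combination of states $\phi_{\xi'}$ with $D(\xi')=D(\xi)$.
\item $\cU^*H_\Lambda\,\cU\phi_\xi=\big(E(\xi)+\sum_X\mathsf k_X\big)\phi_\xi+\tO(m\,w^{M/4})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $H=H_\Lambda$. Let $\mathcal E$ be the function of the block charges that equals $E(\xi)$ on the sector of $\sigma_\xi$. We show by induction on $q\ge1$ that there is $\cU_q$ of the stated form with
\[
\cU_q^*H\cU_q=H+V+\tO(m\,w^{M/4}),\qquad H+V=\mathcal E+\sum_X\mathsf k_X+\sum_Xr_X .
\]
Here $V,\mathsf k,r$ are symmetric local sums, $\mathsf k$ satisfies Item 1, and
\[
\|V_X\|_*+\|\mathsf k_X\|_*\lesssim w^\gamma,\qquad\|r_X\phi_\xi\|_*\lesssim w^{q\gamma}\quad\text{for all $\xi$ on $X$ with }|\xi_j|\le2 .
\]
For $q=1$, take $\cU_1=1$ and $V=\mathsf k=0$. The terms $r_X$ are the block Hamiltonians minus their parts of $\mathcal E$, and the couplings between blocks. The bound is \eqref{eq:quasi}.

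For the induction step, fix a term $r_X$, and enlarge $X$ by one block on each side where this is possible. Below, $\xi,\xi'$ are displacements on $X$ with entries in $[-2,2]$, and $P$ projects onto the span of these $\phi_\xi$. For each $\xi$, take $G,\Pi$ from Lemma \ref{lem:par} with $D_0=D(\xi)$. Set
\[
v_\xi=(1-P)r_X\phi_\xi,\qquad\psi_\xi=-(1-P)Gv_\xi,\qquad\tilde v_\xi=(1-P)(1-\Pi)\chi v_\xi,
\]
and
\[
S_X=\sum_\xi\big(\ket{\psi_\xi}\bra{\phi_\xi}-\ket{\phi_\xi}\bra{\psi_\xi}\big)+\sum_{D(\xi')\ne D(\xi)}\frac{\langle\phi_{\xi'},r_X\phi_\xi\rangle}{D(\xi)-D(\xi')}\ket{\phi_{\xi'}}\bra{\phi_\xi}.
\]
This operator is antisymmetric, and $\|S_X\|_*\lesssim w^{q\gamma}$.

The projection $P$ commutes with $\Pi$, and $\|[H_X,P]\|_*\lesssim w^\gamma$ by \eqref{eq:quasi}. The couplings across the ends of $X$ annihilate the dressed states. They also annihilate their images under $S_X$, by the last statement of Lemma \ref{lem:par}. So \eqref{eq:par} and \eqref{eq:quasi} give
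\begin{equation}\label{eq:hom}
[H,S_X]\phi_\xi=-(1-\Pi)r_X\phi_\xi+\tilde v_\xi
\end{equation}
up to an error of $*$-norm $\lesssim w^{(q+1)\gamma}$. Here both sides are tensored with dressed states on the blocks adjacent to $X$.

Let $Z_X=\sum_\xi(\ket{\tilde v_\xi}\bra{\phi_\xi}+\ket{\phi_\xi}\bra{\tilde v_\xi})$. Let $\mathsf k'_X$ be obtained from $r_X$ by keeping the matrix elements between dressed states of equal dipole moment, at least one of which lies in the range of $P$. Both operators are symmetric and have $*$-norm $\lesssim w^{q\gamma}$. They satisfy $Z_X\phi_\xi=\tilde v_\xi$ and $\mathsf k'_X\phi_\xi=\Pi r_X\phi_\xi$. By \eqref{eq:chi}, we also have $\|Z_X\|\lesssim w^{M/4}$.

Put $S=\sum_XS_X$, and similarly for $Z$ and $\mathsf k'$. Taylor's formula to a fixed order exceeding $M/(4\gamma)$ gives
\[
e^{-S}(H+V)e^S=H+V+[H,S]+V'+\tO(m\,w^{M/4}),
\]
where $V'$ consists of $[V,S]$ and the iterated commutators. Its terms have $*$-norm $\lesssim w^{(q+1)\gamma}$. Indeed, commuting with $H$ costs a factor $\lesssim1$: since each term conserves the particle number, only differences of positions enter its commutator with $D$.

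We now take $\cU_{q+1}=\cU_qe^S$ and replace
\[
V\to V+[H,S]+V'-Z,\qquad\mathsf k\to\mathsf k+\mathsf k',\qquad r\to(r+[H,S]-\mathsf k'-Z)+V' .
\]
By \eqref{eq:hom}, the new terms have the required bounds. We stop when $q\gamma\ge M/4$. The number of steps, and the growth of the range in each step, depend only on $M$.
\end{proof}

Two consequences of the form of $\cU$ will be used. For a fixed local operator $A$ we have $\|[\cU,A]\|\lesssim w^\gamma$. For bounded $m$ we have $\|\cU-1\|\lesssim w^\gamma$.

\section{The kink has a periodic effective Hamiltonian}\label{sec:kink}

We now choose the pattern. Let $p=R+1$ and $b=3(R+2)^3$. Put $a_i=\ell+b^i$ for $1\le i\le p$, and extend this sequence $p$-periodically. The $i$-th filled domain and the empty domain after it get the same length:
\[
y_{2i-1}-y_{2i-2}=y_{2i}-y_{2i-1}=a_i,\qquad1\le i\le m .
\]
The interval $\Lambda$ extends $\ell$ sites beyond the extreme walls. For integers $s=(s_0,\dots,s_{m+1})$, define $\xi(s)$ by
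\[
\xi_{2i-1}=-2s_i,\qquad\xi_{2i}=-s_i-s_{i+1}.
\]
The \emph{kink} $\xi^k$, $0\le k\le m$, corresponds to $s_i=1$ for $i\le k$ and $s_i=0$ for $i>k$. The walls to the left of $y_{2k}$ are thus shifted by $-2$, and those to its right are not shifted.

\begin{lemma}\label{lem:kink}
Let $\xi=\xi(s)$ with all $s_i\in\{0,1\}$. Suppose that $\xi'$ has the same particle number and dipole moment, and differs from $\xi$ on at most $R$ consecutive walls, by at most $R$ on each. Then $\xi'=\xi(s')$, where $s'_0=s_0$, $s'_{m+1}=s_{m+1}$ and
\[
\sum_{i=0}^m(s'_i-s'_{i+1})^2=\sum_{i=0}^m(s_i-s_{i+1})^2 .
\]
In particular, if $s$ is constant then $\xi'=\xi$, and if $\xi$ is a kink then so is $\xi'$.
\end{lemma}

\begin{proof}
Let $J_j=\sum_{i\le j}\varsigma_i(\xi'_i-\xi_i)$, so that $J_{-1}=J_{2m}=0$. Summation by parts in \eqref{eq:dipole} gives
\begin{equation}\label{eq:parts}
D(\xi')-D(\xi)=-\sum_{i=1}^ma_i\,(J_{2i-2}+J_{2i-1})+Q(\xi')-Q(\xi).
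\end{equation}
The integers $J_{2i-2}+J_{2i-1}$ and $Q(\xi')-Q(\xi)$ are smaller than $b$ in modulus. The former vanish outside $p$ consecutive values of $i$. Since $\ell$ is large, the coefficient of $\ell$ in \eqref{eq:parts} vanishes. Reducing the rest modulo $b,b^2,\dots$, we see that all these integers vanish.

It follows that $\xi'=\xi(s')$ with $s_i'=s_i+J_{2i-2}$ for $1\le i\le m$, and that $Q(\xi')=Q(\xi)$. We conclude with the identity
\[
Q(\xi(s))=\frac12\sum_{i=1}^m4s_i^2-\frac12\sum_{i=0}^m(s_i+s_{i+1})^2=\frac12\sum_{i=0}^m(s_i-s_{i+1})^2-s_0^2-s_{m+1}^2 .\qedhere
\]
\end{proof}

The same formulas show that all kinks have the same particle number and the same energy $E=E(\xi^k)$. Put
\[
\Theta_k=\cU\phi_{\xi^k},\qquad\sH^\Lambda_{k'k}=\sum_X\langle\phi_{\xi^{k'}},\mathsf k_X\phi_{\xi^k}\rangle .
\]
The vectors $\Theta_k$ are orthonormal. By Theorem \ref{thm:normal} and Lemma \ref{lem:kink},
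\begin{equation}\label{eq:eff}
(H_\Lambda-E)\Theta_k=\sum_{k'}\sH^\Lambda_{k'k}\Theta_{k'}+\tO(m\,w^{M/4}).
\end{equation}

\begin{lemma}\label{lem:per}
There is a real symmetric matrix $\sH$ on $\Z$, of range $R$ and independent of $m$, with $\sH_{k'+p,k+p}=\sH_{k'k}$, such that
\[
\sH^\Lambda_{k'k}=\sH_{k'k}+c_\Lambda\delta_{k'k}+\tO(m\,w^{M/4})
\]
for a constant $c_\Lambda$ and all $k,k'$ outside a bounded neighbourhood of $\{0,m\}$.
\end{lemma}

\begin{proof}
Away from the ends, the terms $\mathsf k_X$ are periodic and independent of $m$. So are the off-diagonal entries. On the diagonal, $\sH^\Lambda_{k+p,k+p}-\sH^\Lambda_{kk}=\epsilon_1-\epsilon_0$. Here $\epsilon_1$ and $\epsilon_0$ are the sums of $\langle\phi_\xi,\mathsf k_X\phi_\xi\rangle$ over one period, for $\xi\equiv-2$ and $\xi\equiv0$ respectively. It suffices to show that $|\epsilon_1-\epsilon_0|\lesssim w^{M/4}$.

Take $m=np$ with $n$ large but bounded. Apply Theorem \ref{thm:normal} twice on the same $\Lambda$: once with the walls $y_j$ and $\xi\equiv-2$, and once with the walls $y_j-2$ and $\xi\equiv0$. The operator $H_\Lambda$, the dressed state and its energy $E(\xi)$ are the same in both cases. By Lemma \ref{lem:kink} we get two approximate eigenvectors, with errors $\tO(w^{M/4})$ and overlap $1-o(1)$. Their approximate eigenvalues must therefore agree up to $\tO(w^{M/4})$. These are $E(\xi)+n\epsilon_1+c_1$ and $E(\xi)+n\epsilon_0+c_0$, with boundary terms $c_0,c_1$ independent of $n$. Subtracting the relations for $n$ and $n+1$ gives the claim.
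\end{proof}

\section{The kink has a dispersive band}\label{sec:flat}

In this section $m=m_0$ is bounded and even. We take it so large that $k_0=m_0/2$ is more than $2pR+2p$ away from the neighbourhood excluded in Lemma \ref{lem:per}. We add a constant to $\sH$ so that $c_\Lambda=0$ for this chain. Our goal is the following.

\begin{theorem}\label{thm:flat}
For almost every real $(z,u)$ with $|z|<z_1/6$ and $|u|<\frac12$, there is a sequence of scales $\ell\to\infty$ at which $(z,u)$ is nonresonant and
\[
\|\sH\|\lesssim w^2,\qquad\Big|\sum_{k=1}^p(\sH^p)_{k+p,k}\Big|\gtrsim w^{2p}.
\]
In the second bound, the term $o(1)$ may depend on $(z,u)$.
\end{theorem}

We first approximate $\sH^\Lambda$ by an analytic function of the parameters. It is an analogue of the interaction matrix for multiple wells \cite{HS}.

\begin{lemma}\label{lem:mu}
There is a matrix $\mu=(\mu_{k'k})_{0\le k,k'\le m_0}$, whose entries are polynomials in $z$, $u$, the $e^I$, and the entries of the $\varphi^I$ and of the reduced resolvents $\mathsf G$, such that:
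\begin{enumerate}
\item $\|\mu\|\le C^\ell\,\Gamma_\ell^{\,C}$.
\item At nonresonant points, $\|\mu\|\lesssim w^2$.
\item At real nonresonant points, $\sH^\Lambda=\mu+\tO(w^{2+\gamma})$.
\item For $u=\ii/4$, fixed large $\ell$ and $z\to0$, we have $\mu_{k'k}=O(z^{2\ell|k-k'|-C})$ and $\mu_{k,k-1}=z^{2a_k}\big(\mathsf t(a_k)+O(z)\big)$, where
\begin{equation}\label{eq:t}
\mathsf t(a)=-\frac{u}{a(a+u)}\prod_{i=1}^{a-1}\frac1{(i+u)^2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Trial states.} Let $\mathcal R$ be the set of $\xi$ that have the particle number and dipole moment of the kinks. We bound their entries by a constant large enough to cover all charges occurring below. For $\xi\in\mathcal R$, let $\Psi_\xi$ be the product of the vectors $\varphi^{I_1}$ built on the walls $y_j+\xi_j$, restricted to diagrams with
\[
\sum_j\hk(\lambda_j)\le\ell-\sqrt\ell .
\]
Such diagrams touch neither each other nor the ends of $\Lambda$. They therefore label configurations $\sigma$ with $\delta(\sigma,\sigma_\xi)=\sum_j\hk(\lambda_j)$, on which $H_\Lambda$ acts as $D(\xi)$ plus the sum of the wall operators. The charges are bounded because $|\lambda_j|\le4\ell$. By Lemma \ref{lem:wall},
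\begin{equation}\label{eq:Psi}
|\Psi_\xi(\sigma)|\lesssim w^{\delta(\sigma,\sigma_\xi)/\ell},\qquad\|\Psi_\xi\|_*\lesssim1,\qquad\|\Psi_\xi-\phi_\xi\|\lesssim w^\gamma .
\end{equation}

The residual $\rho_\xi=(H_\Lambda-E)\Psi_\xi$ comes only from the two truncations. The truncation of $|\lambda_j|$ contributes $\tO(w^2)$, by Item 1 of Lemma \ref{lem:wall}. The truncation of the hook lengths contributes $\tO(w)$, on configurations with $\delta(\sigma,\sigma_\xi)=\ell-\sqrt\ell+O(1)$.

If $\xi'\in\mathcal R$ differs from $\xi$, then at least two of the $J_j$ in \eqref{eq:parts} are nonzero, so $\delta(\sigma_\xi,\sigma_{\xi'})\ge2\ell-O(1)$. The configurations just described therefore have $\delta(\sigma,\sigma_{\xi'})\ge\ell-o(\ell)$ for every $\xi'\in\mathcal R$, including $\xi'=\xi$. We conclude that
\begin{equation}\label{eq:rho}
\|\rho_\xi\|\lesssim w,\qquad\|\rho_\xi\|_*\lesssim1,\qquad|\langle\Psi_{\xi'},\rho_\xi\rangle|\lesssim w^2 .
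\end{equation}

\emph{Definition of $\mu$.} Apply Lemma \ref{lem:par} with $X=\Lambda$ and the energy $E$ of the kinks. For a kink $\xi$, put
\[
v_\xi=\sum_{0\le j\le M/(4\gamma)}Y^j\rho_\xi,\qquad\widetilde\Psi_\xi=\Psi_\xi-Gv_\xi,\qquad\mu_{\xi'\xi}=\langle\phi_{\xi'},v_\xi\rangle\quad(\xi'\in\mathcal R).
\]
The matrix in the statement is the restriction to kinks $\xi'$. The cuts defining $G$ do not depend on $(z,u)$. This gives the polynomial structure, with bounded degree in the reduced resolvents, and hence Item 1. At nonresonant points $\|Gv_\xi\|\lesssim w$, and \eqref{eq:par} and \eqref{eq:chi} give
\begin{equation}\label{eq:tilde}
(H_\Lambda-E)\widetilde\Psi_\xi=\sum_{\xi''\in\mathcal R}\mu_{\xi''\xi}\,\phi_{\xi''}+\tO(w^3).
\end{equation}

\emph{Item 2.} Pair \eqref{eq:tilde} with $\Psi_{\xi'}$. The left side becomes $\langle\Psi_{\xi'},\rho_\xi\rangle-\langle\rho_{\xi'},Gv_\xi\rangle$, which is $\tO(w^2)$ by \eqref{eq:rho}. The matrix $\langle\Psi_{\xi'},\phi_{\xi''}\rangle$ is $1+\tO(w^\gamma)$. Hence $|\mu_{\xi''\xi}|\lesssim w^2$ for all $\xi''\in\mathcal R$.

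\emph{Item 3.} Pair \eqref{eq:tilde} with $\Theta_{k'}$ and use \eqref{eq:eff}. Both $\Theta_k$ and $\widetilde\Psi_{\xi^k}$ equal $\phi_{\xi^k}+\tO(w^\gamma)$. We obtain $\sH^\Lambda(1+\tO(w^\gamma))=\mu+\tO(w^{2+\gamma})$, which gives the claim.

\emph{Item 4.} For $u=\ii/4$, all $|z|\le z_1$ are nonresonant by Lemma \ref{lem:res}, and everything is holomorphic in $z$. Consider the matrices with entries $A_{\sigma\sigma'}=O(z^{\dist(\sigma,\sigma')})$. They are closed under sums and products, and under inversion if the value at $z=0$ is invertible. So they include $H_\Lambda$, $\Pi$, $\pi$, $\mathsf G$, and hence $G$ and $Y$. It follows that
\[
\widetilde\Psi_\xi(\sigma)=c(\sigma)\,z^{\dist(\sigma,\sigma_\xi)}+\text{higher orders},\qquad\mu_{\xi'\xi}=O(z^{\dist(\sigma_{\xi'},\sigma_\xi)}),
\]
with $c(\sigma_\xi)=1$. This proves the first assertion.

Now let $\xi=\xi^{k-1}$, $\xi'=\xi^k$ and $a=a_k$. The two sharp configurations differ by
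\[
0\,1^{a+1}\,0^{a}\,1\ \longrightarrow\ 1^a\,0^{a+1}\,1\,1 .
\]
A hole moves $a$ steps to the right, and so does a particle. The configurations on shortest paths are
\[
1^i\,0\,1^{a-i}\,0^j\,1\,0^{a-j}\,1,\qquad0\le i,j\le a .
\]
Counting broken bonds, we find that their values of $H_\Lambda-E$ at $z=0$ are
\[
\varepsilon(i,j)=\varepsilon'_i+\varepsilon''_j-u\mathbf 1_{(i,j)=(a,0)},\qquad\varepsilon'_i=-i-u\mathbf 1_{0<i<a},\quad\varepsilon''_j=j-u\mathbf 1_{0<j<a}.
\]

Take the coefficient of $z^{i+j}$ in \eqref{eq:tilde} at the configuration $(i,j)$. Our bounds are uniform as $z\to0$, so the error term vanishes to order $3\ell-o(\ell)$ and does not contribute. A term $\xi''$ can contribute only if $\sigma_{\xi''}$ lies on a shortest path from $(0,0)$ to $(i,j)$. The only elements of $\mathcal R$ in the grid are $\xi$ and $\xi'$, and $\mu_{\xi\xi}$ vanishes at $z=0$. Hence
\[
\varepsilon(i,j)\,c(i,j)+c(i-1,j)+c(i,j-1)=0\qquad\text{for }(i,j)\ne(a,a),
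\]
with $c=0$ at negative indices, and the coefficient of $z^{2a}$ in $\mu_{\xi'\xi}$ is $c(a-1,a)+c(a,a-1)$. This coefficient is thus the sum, over increasing paths from $(0,0)$ to $(a,a)$, of the product of $-1/\varepsilon$ over the interior vertices.

If we omit the term $-u$ at the corner $(a,0)$, the recursion has the solution
\[
c(i,j)=\prod_{i'=1}^i\frac{-1}{\varepsilon'_{i'}}\ \prod_{j'=1}^j\frac{-1}{\varepsilon''_{j'}} .
\]
The path sum is then $-(\varepsilon'_a+\varepsilon''_a)c(a,a)=0$. Only one path visits $(a,0)$. So the true sum is the change in the weight of this path, which is $\big(\frac1{a+u}-\frac1a\big)\prod_{i=1}^{a-1}(i+u)^{-2}=\mathsf t(a)$.
\end{proof}

We do not know that this Taylor coefficient dominates at fixed $z$. However, it saturates the upper bound $w^2$ on the logarithmic scale, and that is enough.

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Define
\[
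f_\ell(z,u)=\sum_{k=k_0+1}^{k_0+p}(\mu^p)_{k+p,k},\qquad F_\ell=2p+\frac{\log|f_\ell|}{\ell\log\ell}.
\]
By Lemmas \ref{lem:per} and \ref{lem:mu}, at real nonresonant points $\|\sH\|\lesssim w^2$, and the sum in the theorem is $f_\ell+\tO(w^{2p+\gamma})$. By Lemma \ref{lem:res} and Borel--Cantelli, almost every point is nonresonant at all large scales. So it suffices to show that $\limsup_\ell F_\ell\ge0$ almost everywhere. We know that $F_\ell\le o(1)$ at all nonresonant points, real or complex.

\emph{Step 1: $u=\ii/4$.} Expand $(\mu^p)_{k+p,k}$ in paths of $p$ steps. The path with all steps equal to $+1$ has order $n=2\sum_{i=1}^pa_i=2p\ell+O(1)$ in $z$. Every other path has a backward step or a diagonal step. By Item 2 of Lemma \ref{lem:mu}, diagonal entries vanish to order $2\ell-o(\ell)$. So the other paths have order at least $(2p+2)\ell-o(\ell)$, and
\[
f_\ell(z,\ii/4)=z^n\,p\prod_{i=1}^p\mathsf t(a_i)\cdot\tilde f_\ell(z),\qquad\tilde f_\ell(0)=1,
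\]
with $\tilde f_\ell$ holomorphic. By \eqref{eq:t}, $|\mathsf t(a_i)|\ge C^{-\ell}\ell^{-2\ell}$. The upper bound on $F_\ell$ then gives $\log\max_{|z|\le z_1}|\tilde f_\ell|=o(\ell\log\ell)$.

We use Cartan's minimum modulus theorem \cite[Ch.~I, Thm.~11]{Levin}. It states that if $f$ is holomorphic on $|z|\le2er$, $f(0)=1$ and $0<\eta<1$, then
\[
\log|f(z)|\ge-\Big(2+\log\frac{3e}{2\eta}\Big)\log\max_{|z'|\le2er}|f(z')|
\]
for $|z|\le r$ outside discs whose radii sum to at most $4\eta r$. It follows that $F_\ell(\cdot,\ii/4)\to0$ in measure on the real interval $|z|<z_1/6$. Along a subsequence, the convergence holds for almost every $z$. Fix such a $z$.

\emph{Step 2: real $u$.} Let $\Omega=\{|u|<\frac12,\ \im u>0\}$, and let $\varpi$ be the harmonic measure on $\partial\Omega$ seen from $\ii/4$. It has a bounded density, which is positive on the open diameter. The function $f_\ell(z,\cdot)$ is meromorphic near $\overline\Omega$ and has no poles in $\Omega$, by Lemma \ref{lem:res}. Therefore
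\begin{equation}\label{eq:PJ}
F_\ell(z,\ii/4)\le\int_{\partial\Omega}F_\ell(z,u)\,d\varpi(u).
\end{equation}
A pole $u_0$ on the boundary is harmless, since $\log|u-u_0|$ equals its own Poisson integral.

The two parts of Lemma \ref{lem:res} give $\varpi(\Gamma_\ell>s)\le e^{C\ell\log\log\ell}/s$. Hence the integral of $1+\log\Gamma_\ell$ over the resonant set tends to zero. On this set $F_\ell\le C(1+\log\Gamma_\ell)$ by Item 1 of Lemma \ref{lem:mu}, and elsewhere $F_\ell\le o(1)$. So the integral of the positive part of $F_\ell$ tends to zero. By \eqref{eq:PJ} and Step 1, $\int|F_\ell|\,d\varpi\to0$ along the subsequence. Thus $\limsup_\ell F_\ell(z,u)\ge0$ for almost every real $u$, and Fubini's theorem concludes the proof.
\end{proof}

\section{Propagation of the kink}

Fix $(z,u)$ for which Theorem \ref{thm:flat} holds for every integer $M\ge12$. This excludes a null set. Fix an integer $\kappa\ge1$, take $M=12\kappa+60$, and let $\ell\to\infty$ along the corresponding sequence. Put $n=\lceil w^{-\kappa}\rceil$, and let $Q_i$ be the projection onto the kink positions $k<i$.

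\begin{lemma}\label{lem:packet}
There are a unit vector $\psi\in\ell^2(\Z)$ supported in $[-2pn,0)$ and a time $0<t_1\lesssim w^{-\kappa-2}$ such that $\|Q_{pn}e^{-\ii t_1\sH}\psi\|=o(1)$.
\end{lemma}

\begin{proof}
Group the sites into cells $[pj,pj+p)$. Let $\omega_1(q)\le\dots\le\omega_p(q)$ be the eigenvalues of the Bloch matrix of $\sH$. They are Lipschitz, with $|\omega_r'|\le C\|\sH\|\lesssim w^2$. The sum in Theorem \ref{thm:flat} is the first Fourier coefficient of $\sum_r\omega_r^p$. Integrating by parts, we find a band $\omega$ with $\int|\omega'|\gtrsim w^2$. Since $\int\omega'=0$, there is $v\gtrsim w^2$ such that $\{\omega'\ge v\}$ has measure $\gtrsim1$.

The Bloch matrices of period $p$ and range $R$ form a semialgebraic family in the variable $\tan(q/2)$. So do their bands, the derivatives of the bands, and a suitable choice of unit eigenvectors $\mathsf v(q)$. In a semialgebraic family, each function is $C^1$ and monotone on each of a uniformly bounded number of intervals that cover its domain up to finitely many points \cite{vdD}. Hence there is an interval $\mathcal I$ of length $\gtrsim1$ on which $\omega'\ge v$, and on which $\omega'$ and the real and imaginary parts of the entries of $\mathsf v$ are monotone.

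Consider the normalized solution whose component in cell $j$ is
\[
\psi_t(j)=(2\pi|\mathcal I|)^{-1/2}\int_{\mathcal I}e^{\ii(j+n)q-\ii t\omega(q)}\,\mathsf v(q)\,dq,
\]
and put $t_1=4n/v$. One integration by parts, using monotonicity, gives $|\psi_0(j)|\lesssim|j+n|^{-1}$, and $|\psi_{t_1}(j)|\lesssim(3n-j)^{-1}$ for $j\le2n$. So the squared norms of $\psi_0$ outside $-2n\le j<0$, and of $\psi_{t_1}$ on $j\le2n$, are $\lesssim1/n$ and tend to zero. We truncate $\psi_0$ and normalize.
\end{proof}

Take $m$ to be a multiple of $2p$ with $w^{-\kappa-3}\le m\le2w^{-\kappa-3}$. Shift the indices of kinks and domains by $m/2$, so that $k$ ranges over $[-m/2,m/2]$. Let $\Theta$ be the isometry $\psi\mapsto\sum_k\psi_k\Theta_k$.

By \eqref{eq:eff} and Lemma \ref{lem:per}, there is a real symmetric matrix $\sH'$ of range $R$, equal to $\sH$ except near the ends, with
\[
\|(H_\Lambda-E-c_\Lambda)\Theta-\Theta\sH'\|\lesssim m^{3/2}w^{M/4}.
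\]
It has norm $\lesssim1$, because the off-diagonal entries of $\sH^\Lambda$ and the differences of consecutive diagonal entries are $\tO(w^\gamma)$. By Duhamel's formula and the choice of $M$,
\begin{equation}\label{eq:dyn}
\sup_{|t|\le t_1}\big\|e^{-\ii t(H_\Lambda-E-c_\Lambda)}\Theta-\Theta e^{-\ii t\sH'}\big\|=o(1).
\end{equation}
Since $t_1\lesssim wm$, the ends of the chain play no role. Lemma \ref{lem:packet} holds for $\sH'$, because the two power series applied to $\psi$ agree up to order $m/(4R)$. Likewise, by \eqref{eq:LR}, we may replace $\tau_t$ by $\tau_t^\Lambda$ for local observables in the middle half of $\Lambda$ and $|t|\le t_1$.

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Let $x_i=y_{2i-1}-\frac12$ be the last site of the $i$-th filled domain. In $\sigma_{\xi^k}$, it is occupied if and only if $k<i$. The operator $n_{x_i}$ preserves the block charges, which distinguish the kinks. So Item 1 of Lemma \ref{lem:wall} and $\|[\cU,n_{x_i}]\|=o(1)$ give
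\begin{equation}\label{eq:n}
\|n_{x_i}\Theta-\Theta Q_i\|\le C|z|+o(1),
\end{equation}
with an absolute constant $C$.

Let $Q(t)=e^{\ii t\sH'}Q_{pn}e^{-\ii t\sH'}$. The continuous function $\|(1-Q(t))Q_0\|^2$ vanishes at $t=0$ and equals $1-o(1)$ at $t=t_1$. Choose $t\le t_1$ at which it equals $\frac12$. Then there is a unit vector $\psi'=Q_0\psi'$ with $Q_0Q(t)\psi'=\frac12\psi'$. The vector $[Q(t),Q_0]\psi'=(Q(t)-\frac12)\psi'$ has norm $\frac12$. By \eqref{eq:dyn} and \eqref{eq:n},
\[
\|[\tau_t(n_{x_{pn}}),n_{x_0}]\|\ge\tfrac12-C|z|-o(1)\ge\tfrac13,
\]
provided $z_0\le z_1/6$ is small enough. Place the pattern so that $x_0=0$, and put $L=x_{pn}\ge w^{-\kappa}$. Then $t\le w^{-\kappa-3}\le L^{1+3/\kappa}$. Since $\kappa$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lbit}]
For a half-integer $y$, consider the vector $\varphi^{I_0}$ built on a single wall at $y$ with the filled side on the left. By Lemma \ref{lem:wall} it converges in $\ell^2$ as $\ell\to\infty$. Let $\omega_y$ be the state on $\mathcal A$ defined by the limit.

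Take $\kappa=1$, and place the pattern so that $x_0=y-\frac12$. This wall is at $y$ in the kinks with $k<0$, and at $y-2$ in those with $k\ge0$. Let $A'\in\mathcal A$ be local, and let $\psi$ be the wave packet of Lemma \ref{lem:packet}. By \eqref{eq:dyn} and $\|[\cU,A']\|=o(1)$,
\[
(\Theta\psi,A'\Theta\psi)\to\omega_y(A'),\qquad(\Theta\psi,\tau^\Lambda_{t_1}(A')\Theta\psi)\to\omega_{y-2}(A').
\]
If $A$ is conserved, then $\|\tau^\Lambda_{t_1}(A')-A'\|\le2\|A-A'\|+o(1)$. Letting first $\ell\to\infty$ and then $A'\to A$, we obtain $\omega_y(A)=\omega_{y-2}(A)$ for every $y$.

Finally, $\omega_y(A)$ tends to $\omega_{\rm full}(A)$ as $y\to+\infty$ and to $\omega_{\rm empty}(A)$ as $y\to-\infty$. So these two values agree. As the two states assign the values $1$ and $0$ to $n_0$, we also get $\|A-n_0\|\ge\frac12$.
\end{proof}

\end{document}
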